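\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Projections of self-similar measures with algebraic contraction]
{Absolute continuity in each direction for planar self-similar measures
with algebraic contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu$ be a planar homogeneous self-similar measure with an irrational
rotation, dimension greater than $1$, and an algebraic contraction $\lambda$.
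We show that if $1/\lambda$ is not a complex Pisot or Salem number, then all
projections of $\nu$ lie in $L^q(\R)$ for some $q>1$ and depend on the
direction continuously in norm. For Pisot and Salem numbers the same holds
under a Diophantine condition on the translations. No separation is assumed.
Under strong separation we obtain dimension conservation in each direction
and, away from Salem numbers, we determine exactly which algebraic systems
have a singular projection.
\end{abstract}

\maketitle

\section{Introduction}

Fix $\lambda\in\C$ with $0<|\lambda|<1$ and $\arg\lambda\notin\pi\Q$, and let
$\nu$ be a self-similar measure, with positive weights, for the IFS
\begin{equation}\label{eq:IFS}
\{w\mapsto\lambda w+a_i\}_{i\in\Lambda}.
\end{equation}
For $z$ in the unit circle $S$ put $P_zw=\re(\bar zw)$, and let $\nu_{z,w}$ be
the conditional measure of $\nu$ on the fibre of $P_z$ through $w$. Assuming
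$\dim_H\nu>1$, we ask whether \emph{every} projection $P_z\nu$ is absolutely
continuous.

Under the strong separation condition (SSC) every projection has dimension
$1$, by Hochman and Shmerkin \cite{HS}, and the singular directions form a set
of dimension $0$, by Shmerkin and Solomyak \cite{SS1}. Rapaport \cite{Rap1}
found an example in which this set is residual. He then showed in \cite{Rap2}
that such examples are rare. There is a set $\mathcal E$, with
$\dim_H\mathcal E=0$, such that if $\lambda\notin\mathcal E$ and the SSC holds,
then all the $P_z\nu$ lie in some $L^q(\R)$, the map $z\mapsto P_z\nu$ is weakly
continuous, and the slices have dimension $\dim_H\nu-1$. The set $\mathcal E$
is removed in order to have power Fourier decay. For a general algebraic
parameter such decay is not known, and so the theorem says nothing about, for
instance, a general $\lambda\in\Q(i)$.

Explicit conditions have recently been found in settings where the rotations
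perform a mixing random walk. For $\R^d$ with $d\ge3$ see Algom, Rodriguez
Hertz and Wang \cite{ARW} and Jin and Sahlsten \cite{JS1}. In the plane, Jin
and Sahlsten \cite{JS2} prove that all projections are absolutely continuous
when the angles are simultaneously Diophantine with exponent $\tau$ and the
measure has finite $s$-energy for some $1+2\tau\le s<2$. A single angle has
$\tau\ge1$, so this never applies to (\ref{eq:IFS}).

In this paper we remove from the exceptional set of \cite{Rap2} all algebraic
numbers other than the reciprocals of complex Pisot and Salem numbers. We also
dispense with separation and replace weak continuity by norm continuity. The
arithmetic terms below are defined in Section \ref{sec:prelim}, and a more
precise statement appears in Section \ref{sec:results}.

\begin{thm*}
Suppose that $\lambda$ is algebraic, that $\dim_H\nu>1$, and that one of the
following holds:
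\begin{itemize}
\item[(A)] $1/\lambda$ is neither a complex Pisot number nor a complex Salem
number;
\item[(B)] some ratio of two nonzero differences $a_i-a_j$ is Diophantine over
$\Q(\lambda)$.
\end{itemize}
Then there is $q>1$ such that $P_z\nu\in L^q(\R)$ for all $z\in S$, and
$z\mapsto P_z\nu$ is continuous in the norm of $L^q(\R)$. If the SSC holds,
then for each $z$ the measure $\nu_{z,w}$ has exact dimension $\dim_H\nu-1$ for
$\nu$-a.e.\ $w$.
\end{thm*}

Condition (A) holds whenever $1/\lambda$ is not an algebraic integer. Condition
(B) holds whenever some ratio is algebraic and lies outside $\Q(\lambda)$.
Together with a converse for Pisot numbers, this gives a classification.

\begin{cor*}
Suppose that $\lambda$ and the $a_i$ are algebraic, that $1/\lambda$ is not a
complex Salem number, that the SSC holds, and that $\dim_H\nu>1$. Then $\nu$
has a singular projection if and only if $1/\lambda$ is a complex Pisot number
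and all ratios of nonzero differences $a_i-a_j$ belong to $\Q(\lambda)$.
\end{cor*}

The best possible statement would be that only reciprocals of complex Pisot
numbers admit singular projections. We do not prove this. Our results leave
open the transcendental members of $\mathcal E$, and the complex Salem numbers
when (B) fails.

We describe the proof. As in \cite{Sh1}, we split $\nu$ into a large
convolution factor and a few small ones. For the small factors we only have
logarithmic Fourier decay, by arguments of the kind found in \cite{BS} and
\cite{VY}. At scale $|\lambda|^N$ this gains a factor $N^{-c}$, whereas
dimension theory bounds the $L^q$ norms of the projections of the large factor
only by $e^{o(N)}$. We reduce this bound to $(\log N)^{O(1)}$ in two steps.

First, we strengthen the Erd\H{o}s--Kahane count (see \cite{PSS}) by observing
that a late block of ``carries'' determines a frequency. Combined with Baker's
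theorem, this shows that in any fixed direction the norm can grow
substantially at no more than $\exp((\log N)^{1/3})$ of the first $N$ scales.
Second, we construct from the minimal polynomial an inequality of logarithmic
Sobolev type, whose constant does not depend on the number of digits involved.
It removes the growth at the remaining scales. Differences of smoothings were
used to study prescribed projections in \cite{ARW,JS1}. The idea that digits
far above a given scale can smooth the measure at that scale comes from the
work of Varj\'u \cite{Va} and Kittle \cite{Ki}.

Sections \ref{sec:prelim} and \ref{sec:results} contain the definitions and the
statements. The first step is carried out in Sections \ref{sec:count} and
\ref{sec:scales}, and the inequality is proved in Section \ref{sec:smooth}. In
Section \ref{sec:main} we prove the main theorem, and in Section
\ref{sec:rest} the converse and the corollaries.

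\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, $\lfloor x\rceil=\lfloor x+\frac12\rfloor$ and
$\|x\|_\T=|x-\lfloor x\rceil|$. The Fourier transform is
$\widehat\sigma(t)=\int e(tx)\,d\sigma(x)$ on $\R$ and
$\widehat\mu(\xi)=\int e(\re(\bar\xi w))\,d\mu(w)$ on $\C$. We let $M_c$ be
multiplication by $c$, put $\tau_bf(x)=f(x-b)$, and denote Lebesgue measure on
$\R$ by $\mathcal L$. Intervals of indices consist of integers. Constants,
including those implicit in $\lesssim$ and $O(\cdot)$, may depend on the
self-similar measures involved and on $q$, but not on the direction or the
scale.

\subsection{Self-similar measures}
A \emph{digit law} is a finitely supported probability measure $\Delta$ on $\C$
with at least two atoms. Let $\nu_{\lambda,\Delta}$ be the infinite convolution
of the measures $M_{\lambda^n}\Delta$, $n\ge0$. It is the self-similar measure
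of the IFS $\{\lambda w+a\}_{a\in\operatorname{supp}\Delta}$ with weights
$\Delta\{a\}$. The SSC means that the images of the attractor under these maps
are disjoint. Let $V(\Delta)$ be the set of nonzero differences of atoms of
$\Delta$. A \emph{digit ratio} is a number $v'/v$ with $v,v'\in V(\Delta)$.
Throughout,
\[
0<|\lambda|<1,\qquad\arg\lambda\notin\pi\Q,\qquad r=|\lambda|,\qquad
\theta=1/\lambda .
\]

\subsection{$L^q$ dimensions}
For $q>1$ and a compactly supported probability measure $\mu$ put
\[
D_q(\mu)=\liminf_{\delta\downarrow0}
\frac{\log\sum_I\mu(I)^q}{(q-1)\log\delta},
\]
where $I$ runs over the cells of the grid of side $\delta$. We use two known
facts about $\mu=\nu_{\lambda,\Delta}$. First, $D_q(\mu)\to\dim_H\mu$ as
$q\downarrow1$ \cite[Theorem 5.1]{SS1}. Second,
\begin{equation}\label{eq:proj}
D_q(P_z\mu)=\min\{1,D_q(\mu)\}\quad\text{for a.e. }z\in S,
\end{equation}
provided that $q\le2$ \cite{HK} or that the SSC holds \cite[Theorem 8.2]{Sh2}.

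\subsection{The sets of parameters}
Consider a nonreal algebraic integer $\theta$, with $|\theta|>1$, whose
conjugates other than $\theta,\bar\theta$ have modulus at most $1$. It is a
\emph{complex Pisot number} if all of these moduli are less than $1$, and a
\emph{complex Salem number} otherwise. In the latter case the minimal
polynomial is reciprocal, so $\theta$ is a unit of even degree at least $6$.

Let $H$ be the absolute Weil height. We use its elementary properties
\cite[Section 1.5]{BG}. These include Liouville's inequality
$|\beta|_*\ge H(\beta)^{-d}$, valid for nonzero $\beta$ in a number field of
degree $d$ and any absolute value $|\cdot|_*$ extending a standard one on $\Q$.
A number $w\in\C$ is \emph{Diophantine over} a number field $F$ if there is $C$
with
\[
|w-\beta|\ge(2H(\beta))^{-C}\quad\text{for all }\beta\in F.
\]
This is so for every algebraic $w\notin F$, and for all $w$ outside a set of
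Hausdorff dimension $0$.

We call $(\lambda,\Delta)$ \emph{admissible} if $\lambda$ is algebraic and
either (A) $\theta$ is not a complex Pisot or Salem number, or (B) some digit
ratio is Diophantine over $\Q(\lambda)$.

Finally, $\mathcal E$ is the $0$-dimensional set of \cite[Section 2.5]{Rap2},
which comes from \cite{SS2}. If $\lambda\notin\mathcal E$, then
$\widehat{\nu_{\lambda^p,\Delta}}$ has power decay for every integer $p\ge1$
and every digit law $\Delta$.

\section{Statement of results}\label{sec:results}

\begin{thm}\label{thm:main}
Suppose that $(\lambda,\Delta)$ is admissible, or that
$\lambda\notin\mathcal E$. Set $\nu=\nu_{\lambda,\Delta}$ and let $1<q<\infty$
satisfy $D_q(\nu)>1$. If $q>2$, assume also the SSC. Then
\begin{enumerate}
\item $P_z\nu\in L^q(\R)$ for all $z\in S$;
\item there are $C,\gamma>0$ such that for all distinct $z,z'\in S$,
\[
\|P_z\nu-P_{z'}\nu\|_q\le C\Bigl(\log\frac3{|z-z'|}\Bigr)^{-\gamma}.
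\]
\end{enumerate}
If the SSC holds then, in addition, for every $z\in S$
\begin{enumerate}
\setcounter{enumi}{2}
\item $\nu_{z,w}$ has exact dimension $\dim_H\nu-1$ for $\nu$-a.e.\ $w$;
\item $P_z\nu$ is equivalent to the restriction of $\mathcal L$ to
$P_z(\operatorname{supp}\nu)$.
\end{enumerate}
\end{thm}

If $\dim_H\nu>1$ then $D_q(\nu)>1$ for some $q\in(1,2]$, so this contains the
theorem in the introduction. The range of $q$ is optimal up to the endpoint
under the SSC, since (1) forces $D_q(\nu)\ge1$. For $\lambda\notin\mathcal E$
and under the SSC, parts (1), (3) and (4) are in \cite[Theorem 3.1]{Rap2}. The
substance of the theorem is the admissible case.

\begin{rem}
Let $\Delta$ be uniform on the cube roots of unity, and let $\lambda=(2+i)/6$
or $\lambda=(7+2i)^{-1/2}$. In both cases $r/(1-r)<\sqrt3/2$, which gives the
SSC. Also $r>1/3$, which gives $D_q(\nu)>1$ for all $q$. Condition (A) holds,
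since $\theta$ is not an algebraic integer in the first case and is conjugate
to $-\theta$ in the second. Hence every projection lies in $L^q(\R)$ for all
$q<\infty$. The second parameter belongs to $\mathcal E$, because $7+2i$ is a
complex Pisot number; see the next theorem.
\end{rem}

The following converse rests on the mechanism of \cite{Rap1}, which goes back
to Erd\H{o}s. See \cite{Br} for related results on the line.

\begin{thm}\label{thm:pisot}
Suppose that $\theta$ is a complex Pisot number, that all digit ratios of
$\Delta$ lie in $\Q(\lambda)$, and that the SSC holds. Then
$\widehat{\nu_{\lambda,\Delta}}$ does not vanish at infinity, and
$P_z\nu_{\lambda,\Delta}$ is singular for a residual set of $z\in S$.
\end{thm}

We also obtain results for sets. The second part concerns non-homogeneous
systems and, in contrast with \cite{JS2}, reaches the threshold $\dim_HK>1$.

\begin{cor}\label{cor:sets}
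Let $K\subset\C$ be a self-similar set with $s=\dim_HK>1$.
\begin{enumerate}
\item If $K=\operatorname{supp}\nu_{\lambda,\Delta}$ for an admissible pair
with the SSC, then
\[
\inf_{z\in S}\mathcal L\{x:\dim_H(K\cap P_z^{-1}\{x\})=s-1\}>0 .
\]
\item Let $K$ be the attractor of $\{f_i(w)=\lambda_iw+a_i\}_{i\in\Lambda}$,
where the $\lambda_i$ are algebraic and $\arg\lambda_i\notin\pi\Q$ for some
$i$. Suppose that some non-archimedean absolute value satisfies
$|\lambda_i|_*\le1$ for all $i$, with at least one strict inequality. Then
$\inf_{z\in S}\mathcal L(P_zK)>0$.
\end{enumerate}
\end{cor}

\section{Proof of the counting estimates}\label{sec:count}

In this section $(\lambda,\Delta)$ is admissible, $V=V(\Delta)$, and
$Q(x)=\sum_{h=0}^dQ_hx^h$ is the minimal polynomial of $\theta$ over $\Z$.
Conditions (A) and (B) are used only through the following lemma.

\begin{lem}\label{lem:window}
There are integers $L\ge3$ and $m_0\ge d$ with the following property. Let
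$m\ge m_0$ and $|\xi|\le2/r$. Suppose that for each $v\in V$ we are given
integers $A_{i,v}$, $m\le i<Lm$, with $|A_{i,v}-\re(\xi v\theta^i)|\le1$ and
\[
\sum_{h=0}^dQ_hA_{i+h,v}=0\quad\text{for }m\le i<Lm-d.
\]
Then $|\xi|\le r^{2m}$.
\end{lem}

\begin{proof}
The constants in this proof do not depend on $L$. Write $Q(x)=(x-\theta)G(x)$,
with $G(x)=\sum_{h<d}G_hx^h$ and $G_h\in\Q(\theta)$. Put $m'=Lm-d$ and
\[
\beta_{i,v}=\sum_{h<d}G_hA_{i+h,v}\quad(m\le i\le m'),\qquad
\beta_v=\beta_{m,v}.
\]
The recurrence says that $\beta_{i+1,v}=\theta\beta_{i,v}$, so
$\beta_v=\theta^{m-m'}\beta_{m',v}$. Since $A_{m+h,v}=O(r^{-m})$ for $h<d$, we
have $H(\beta_v)\le e^{Cm}$. Since $G(\bar\theta)=0$, we have
$\beta_{m',v}=\frac12G(\theta)\xi v\theta^{m'}+O(1)$. Hence
\begin{equation}\label{eq:beta}
\beta_v=\tfrac12G(\theta)\xi v\theta^m+O(r^{(L-1)m}).
\end{equation}
As $G(\theta)\ne0$, it suffices to show that $\beta_v=0$ for some $v$, once $L$
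and $m$ are large. Indeed, (\ref{eq:beta}) then gives $|\xi|=O(r^{Lm})$.

Assume (A). There is an absolute value on $\Q(\theta)$ with $|\theta|_*>1$,
which is either non-archimedean or comes from an embedding that sends $\theta$
to some $\theta'\notin\{\theta,\bar\theta\}$. In both cases
$|\beta_{m',v}|_*=O(1)$. In the first case this is because the $A_{i,v}$ are
integers. In the second it is because $Q(x)/(x-\theta')$ vanishes at both
$\theta$ and $\bar\theta$. Thus $|\beta_v|_*=O(|\theta|_*^{-(L-1)m})$, and for
large $L$ Liouville's inequality forces $\beta_v=0$.

Assume (B), and let $w=v'/v$ be Diophantine over $\Q(\theta)$. By
(\ref{eq:beta}) we have $w\beta_v-\beta_{v'}=O(r^{(L-1)m})$. If $\beta_v\ne0$
then
\[
|w-\beta_{v'}/\beta_v|=O(e^{Cdm}r^{(L-1)m})\quad\text{and}\quad
H(\beta_{v'}/\beta_v)\le e^{2Cm},
\]
which is impossible for large $L$.
\end{proof}

For $\xi\in\C$ define its \emph{carries} and its \emph{energy} by
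\[
c_{i,v}(\xi)=\sum_{h=0}^dQ_h\lfloor\re(\xi v\theta^{i+h})\rceil,\qquad
E_\ell(\xi)=\sum_{i=0}^\ell\sum_{v\in V}\|\re(\xi v\theta^i)\|_\T^2 .
\]
Put $|Q|=\sum_h|Q_h|$. Without the rounding, the sum defining $c_{i,v}$ would
vanish. Hence $|c_{i,v}|\le|Q|$, and $c_{i,v}\ne0$ implies that
$\|\re(\xi v\theta^{i+h})\|_\T\ge1/|Q|$ for some $0\le h\le d$. Therefore, with
$C_0=(d+1)|Q|^2$,
\begin{equation}\label{eq:carries}
\#\{(i,v):0\le i\le\ell-d,\ c_{i,v}(\xi)\ne0\}\le C_0E_\ell(\xi).
\end{equation}
Call $(c_{i,v}(\xi):m\le i<Lm-d,\ v\in V)$ the \emph{$m$-block} of $\xi$.
Applying Lemma \ref{lem:window} to differences of nearest integers, we get for
$m\ge m_0$ and $|\xi|,|\xi'|\le1/r$,
\begin{equation}\label{eq:block}
\xi\text{ and }\xi'\text{ have the same $m$-block}
\quad\Longrightarrow\quad|\xi-\xi'|\le r^{2m}.
\end{equation}
In particular, the $m$-block of $\xi$ is nonzero when $r^m\le|\xi|\le1/r$.

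For $z\in S$ and $1\le\ell\le n$ set
\[
E(z,n,\ell)=\min\{E_\ell(t\bar z\lambda^n):t\in\R,\
r^{1-n}\le|t|\le r^{-1-n}\}.
\]
The points $t\bar z\lambda^n$ appearing here have modulus in $[r,1/r]$, so each
of their $m_0L^j$-blocks is nonzero. By (\ref{eq:carries}),
\begin{equation}\label{eq:log}
E(z,n,n)\gtrsim\log n\quad\text{for all large }n.
\end{equation}

The point of the next proposition is that $\epsilon$ may be arbitrarily small.

\begin{prop}\label{prop:count}
There is $C_1>0$, and for each $0<\epsilon<1$ there is $\Gamma>0$, such that
the following holds for all large $N$ and all $z\in S$. Let $m,\ell$ be
integers and $k$ a real number with $m\ge C_1\log N$, $1\le k\le m$ and
$\ell\ge m(2m/k)^\Gamma$. Then
\[
\#\{n\in[\ell,N]:E(z,n,\ell)\le k\}\le e^{\epsilon k}\log\ell .
\]
\end{prop}

\begin{proof}
Put $m_j=L^jm$, $s=\log(2m/k)$ and
\[
s_j=\log\frac{4|Q||V|m_{j+1}}{\epsilon k}.
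\]
Then $0<s_j\le C_\epsilon(j+s)$, so
$\sum_{j<J}1/s_j\ge C_\epsilon^{-1}\log(1+J/s)$. We can therefore choose
$J=\lceil\Gamma's\rceil$, with $\Gamma'$ depending only on $\epsilon$, so that
\begin{equation}\label{eq:harmonic}
\sum_{0\le j<J}\frac{\epsilon}{2s_j}>C_0 .
\end{equation}
For a suitable $\Gamma$ we have $m_J\le m(2m/k)^\Gamma\le\ell$, and so also
$J\le\log\ell$.

Let $\Omega=\{\xi:|\xi|\le1/r,\ E_\ell(\xi)\le k\}$. By (\ref{eq:carries}) and
(\ref{eq:harmonic}), for each $\xi\in\Omega$ there is $j<J$ such that the
$m_j$-block of $\xi$ has at most $\epsilon k/(2s_j)$ nonzero entries. Giving
each nonzero entry the weight $e^{-s_j}$, we see that the number of such blocks
is at most
\[
e^{\epsilon k/2}\bigl(1+2|Q|e^{-s_j}\bigr)^{|V|m_{j+1}}\le e^{\epsilon k}.
\]
By (\ref{eq:block}), $\Omega$ is covered by at most $e^{\epsilon k}\log\ell$
sets of diameter at most $r^{2m}$.

For each $n$ being counted choose $\xi_n=t_n\bar z\lambda^n\in\Omega$, with
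$t_n$ real and $|\xi_n|\ge r$. Then
$\xi_n/\bar\xi_n=\bar z^2(\lambda/\bar\lambda)^n$. The number
$\lambda/\bar\lambda$ is algebraic and is not a root of unity. By Baker's
theorem \cite[Theorem 3.1]{Ba} there is $C$ such that
$|(\lambda/\bar\lambda)^h-1|\ge N^{-C}$ for $1\le h\le N$. Hence
$|\xi_n-\xi_{n'}|\gtrsim N^{-C}$ for $n\ne n'$. If $C_1$ is large, each set of
the cover contains $\xi_n$ for at most one $n$.
\end{proof}

\section{Proof that few scales are exceptional}\label{sec:scales}

Let $\nu$ and $q$ be as in Theorem \ref{thm:main}. Given a prime $p>4$ write
$\Delta_j=M_{\lambda^{j-1}}\Delta$ for $1\le j\le p$, and put
\[
\eta_j=\nu_{\lambda^p,\Delta_j},\qquad
\mu_0=\nu_{\lambda^p,\Delta_5*\dots*\Delta_p},\qquad
\mu_j=\mu_{j-1}*\eta_j\qquad(1\le j\le4).
\]
All of these measures are self-similar with contraction $\lambda^p$, and
$\mu_4=\nu$.

\begin{lem}\label{lem:split}
For all large primes $p$ we have $D_q(P_z\mu_0)=1$ for a.e.\ $z$. If
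$(\lambda,\Delta)$ is admissible, then so is each $(\lambda^p,\Delta_j)$.
\end{lem}

\begin{proof}
Let $b>0$ be the mass of an atom of $\Delta$. Fixing the first $n$ digits of
$\eta_1,\dots,\eta_4$ gives $\nu\ge b^{4n}\mu_0*\eta$, where $\eta$ is a
probability measure on a disc of radius $O(r^{pn})$. For the grid of side
$r^{pn}$ it follows that $\sum_I\mu_0(I)^q\lesssim b^{-4nq}\sum_I\nu(I)^q$.
Hence $D_q(\mu_0)\ge D_q(\nu)-O(1/p)>1$. Up to a translation, the IFS of $\mu_0$
is a subsystem of the $p$th iterate of the IFS of $\nu$, so it has the SSC if
the latter does. Now apply (\ref{eq:proj}).

Condition (B) passes to $(\lambda^p,\Delta_j)$, since the digit ratios are
unchanged and $\Q(\lambda^p)\subset\Q(\lambda)$. If $\theta$ is not an
algebraic integer, neither is $\theta^p$. Finally, let
$\theta'\notin\{\theta,\bar\theta\}$ be a conjugate with $|\theta'|>1$. Then
$\theta'^p\notin\{\theta^p,\bar\theta^p\}$, unless $\theta'/\theta$ or
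$\theta'/\bar\theta$ is a root of unity of order $p$. This excludes at most two
primes.
\end{proof}

Fix such a $p$. \emph{From here to the end of Section \ref{sec:main} we write
$\lambda$ for $\lambda^p$}, and change $r$ and $\theta$ accordingly. We write
$E^{(j)}(z,n,\ell)$ for the quantity $E(z,n,\ell)$ of the pair
$(\lambda,\Delta_j)$.

For a function $f$ on $\R$ let $f_n(x)=r^{-n}f(r^{-n}x)$. We use the following
kernels.
\begin{itemize}
\item $\chi=\frac121_{[-1,1]}$.
\item $\zeta\ge0$ is a Schwartz function of integral $1$, positive on $[-1,1]$,
with $\operatorname{supp}\widehat\zeta\subset(-\frac12,\frac12)$.
\item $\phi$ is a Schwartz function with $\widehat\phi=1$ on $[-1,1]$ and
$\operatorname{supp}\widehat\phi\subset[-1/r,1/r]$.
\item $\psi_n=\phi_n-\phi_{n-1}$. Its Fourier transform is supported on
$r^{1-n}\le|t|\le r^{-1-n}$.
\end{itemize}
For probability measures $\sigma$ on $\R$ and $\mu$ on $\C$ put
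\[
[\sigma]_n=\|\sigma*\chi_n\|_q,\qquad
d_n(\sigma)=\frac{\|\sigma*\psi_n\|_q}{[\sigma]_{n-1}},\qquad
Y_\mu(n)=\sup_{z\in S}[P_z\mu]_n .
\]
The number $[\sigma]_n^q$ is comparable to $r^{-n(q-1)}\sum_I\sigma(I)^q$, where
$I$ runs over the grid of side $r^n$. This gives the following standard facts.
\begin{itemize}
\item[(N1)] $[\sigma*\sigma']_n\le[\sigma]_n$ for every probability measure
$\sigma'$. If $\sigma'$ is supported on an interval of length $O(r^n)$, then
also $[\sigma]_n\lesssim[\sigma*\sigma']_n$.
\item[(N2)] $[\sigma]_{n+1}\lesssim[\sigma]_n\lesssim[\sigma]_{n'}$ for
$n\le n'$.
\item[(N3)] $\|\sigma*f_n\|_q\lesssim[\sigma]_n$ if
$|f(x)|\lesssim(1+x^2)^{-1}$. Also $[\sigma]_n\lesssim\|\sigma*\phi_n\|_q$.
\item[(N4)] $\|\sigma*f\|_q\lesssim r^{n(1-1/q)}[\sigma]_n\|f\|_q$ if $f$ is
supported on an interval of length $O(r^n)$.
\end{itemize}
For the second half of (N3) use $\chi\lesssim\zeta=\zeta*\phi$. For (N4) note
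that the functions $\sigma|_I*f$ have boundedly overlapping supports.

By (N2) and (N3) we have $d_n(\sigma)\lesssim1$ and
$\|\sigma*\phi_n\|_q\le(1+Cd_n(\sigma))\|\sigma*\phi_{n-1}\|_q$. Hence
\begin{equation}\label{eq:growth}
[\sigma]_N\lesssim[\sigma]_{N_0}\exp\Bigl(C\sum_{N_0<n\le N}d_n(\sigma)\Bigr)
\quad\text{for }0\le N_0\le N.
\end{equation}
Also, with $\alpha=\bar\lambda/r$, a change of variables gives
\begin{equation}\label{eq:scaling}
[P_zM_{\lambda^h}\mu]_{h+\ell}=r^{-h(1-1/q)}[P_{\alpha^hz}\mu]_\ell .
\end{equation}

The next lemma is the cocycle argument of \cite{NPS}.

\begin{lem}\label{lem:subexp}
$\log Y_{\mu_0}(n)=o(n)$.
\end{lem}

\begin{proof}
The function $y_n(z)=\log[P_z\mu_0]_n$ is continuous, and
$-C\le y_n\le C(n+1)$. By (N1), (N4) and (\ref{eq:scaling}),
\[
y_{h+\ell}(z)\le y_h(z)+y_\ell(\alpha^hz)+C .
\]
By Lemma \ref{lem:split}, $y_n/n\to0$ almost everywhere. Given $\epsilon>0$,
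bounded convergence yields $\ell$ such that the mean of $y_\ell+C$ over $S$ is
less than $\epsilon\ell$. Rotation by $\alpha^\ell$ is uniquely ergodic, so
iterating the inequality gives $\limsup_n\frac1n\sup_zy_n(z)\le\epsilon$.
\end{proof}

\begin{lem}\label{lem:onescale}
There is $0<c_1\le1$ such that the following holds for $1\le j\le4$, $z\in S$
and $1\le\ell\le n$. First,
\begin{equation}\label{eq:absolute}
\|P_z\mu_j*\psi_n\|_q\lesssim e^{-c_1E^{(j)}(z,n,n)}Y_{\mu_{j-1}}(n).
\end{equation}
Second, if $\sigma$ is the convolution of $P_z\mu_j$ with any probability
measure, then
\begin{equation}\label{eq:relative}
d_n(\sigma)\lesssim e^{-c_1E^{(j)}(z,n,\ell)}Y_{\mu_{j-1}}(\ell)+r^\ell .
\end{equation}
\end{lem}

\begin{proof}
Put $h=n-\ell$ and $E=E^{(j)}(z,n,\ell)$. Expanding $|\widehat{\Delta_j}|^2$ in
cosines gives
\[
|\widehat{\Delta_j}(\xi)|\le
\exp\Bigl(-c\sum_{v\in V(\Delta_j)}\|\re(\bar\xi v)\|_\T^2\Bigr).
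\]
Using the digits with indices $h,\dots,n$, we see that the Fourier transform of
$P_zM_{\lambda^h}\eta_j$ has modulus at most $e^{-cE}$ on the support of
$\widehat{\psi_n}$. So convolution with $P_zM_{\lambda^h}\eta_j*\psi_n$ has norm
$O(e^{-cE})$ on $L^2$, and norm $O(1)$ on $L^1$ and $L^\infty$. By
interpolation its norm on $L^q$ is $O(e^{-c_1E})$. Apply it to
$P_zM_{\lambda^h}\mu_{j-1}*\phi_{n+1}$. Since $\psi_n*\phi_{n+1}=\psi_n$, the
result is $f=P_zM_{\lambda^h}\mu_j*\psi_n$. By (N2), (N3) and
(\ref{eq:scaling}),
\[
\|f\|_q\lesssim r^{-h(1-1/q)}e^{-c_1E}Y_{\mu_{j-1}}(\ell).
\]
For $\ell=n$ this is (\ref{eq:absolute}).

Write $\sigma=\sigma'*P_zM_{\lambda^h}\mu_j$, so that
$\sigma*\psi_n=\sigma'*f$. For a large constant $C$ and $|x|>Cr^h$ we have
$|f(x)|\lesssim r^nx^{-2}=r^\ell r^{-h}(r^{-h}x)^{-2}$. Apply (N4) to the part
of $f$ on $[-Cr^h,Cr^h]$, and (N3) to the rest. This gives
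\[
\|\sigma*\psi_n\|_q\lesssim
\bigl(e^{-c_1E}Y_{\mu_{j-1}}(\ell)+r^\ell\bigr)[\sigma']_h .
\]
Finally, $[\sigma']_h\lesssim[\sigma]_h\lesssim[\sigma]_{n-1}$ by (N1) and (N2).
\end{proof}

\begin{prop}\label{prop:few}
Assume that we are in the admissible case, and let $0<\epsilon<1$. For all
large $N$ and all $z\in S$ there are sets $B_1,B_2\subset[1,N]$ with
\[
|B_1|\le N^\epsilon,\qquad|B_2|\le\exp((\log N)^{1/3}),
\]
such that for every probability measure $\sigma$ on $\R$,
\[
\sum_{n\in[1,N]\setminus B_1}d_n(\sigma*P_z\mu_1)\le\frac1N,\qquad
\sum_{n\in[1,N]\setminus B_2}d_n(\sigma*P_z\mu_2)\le1 .
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:count} to $(\lambda,\Delta_1)$, with
$c_1\epsilon/8$ in place of $\epsilon$. Take $k=(4/c_1)\log N$. Let $m$ be the
least integer with $m\ge\max\{k,C_1\log N\}$ and $r^m\le N^{-3}$, and let
$\ell=\lceil m(2m/k)^\Gamma\rceil$. Then $\ell=O_\epsilon(\log N)$. Let $B_1$
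consist of the $n<\ell$ and of the $n\in[\ell,N]$ with $E^{(1)}(z,n,\ell)\le k$.
Then
\[
|B_1|\le\ell+N^{\epsilon/2}\log\ell\le N^\epsilon .
\]
By Lemma \ref{lem:subexp} we have $Y_{\mu_0}(\ell)\le N$. So
(\ref{eq:relative}) gives $d_n(\sigma*P_z\mu_1)\lesssim N^{-3}$ for
$n\in[1,N]\setminus B_1$, which proves the first estimate. Since $\epsilon$ is
arbitrary, (\ref{eq:growth}) now shows that
\begin{equation}\label{eq:Y1}
\log Y_{\mu_1}(n)\le n^{o(1)}.
\end{equation}

This allows us to repeat the argument with a longer $\ell$. Apply Proposition
\ref{prop:count} to $(\lambda,\Delta_2)$, with $c_1/4$ in place of $\epsilon$.
Take $m=\lceil(\log N)^2\rceil$ and $\ell=\lceil m(2m)^\Gamma\rceil$, so that
the proposition applies for all $1\le k\le m$. By (\ref{eq:Y1}) we have
$\log Y_{\mu_1}(\ell)\le(\log N)^{1/4}$. Put $k_0=(\log N)^{1/3}$. Let $B_2$
consist of the $n<\ell$ and of the $n\in[\ell,N]$ with
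$E^{(2)}(z,n,\ell)\le k_0$. Then $|B_2|\le\ell+e^{k_0/4}\log\ell\le e^{k_0}$.
Grouping the other $n$ according to $k=\lceil E^{(2)}(z,n,\ell)\rceil$, we get
\[
\sum_{n\in[1,N]\setminus B_2}e^{-c_1E^{(2)}(z,n,\ell)}
\le\sum_{k_0\le k\le m}e^{c_1k/4-c_1(k-1)}\log\ell+Ne^{-c_1m}
\le e^{-c_1k_0/2}.
\]
By (\ref{eq:relative}), the second sum in the statement is at most a constant
times
\[
\exp\bigl((\log N)^{1/4}-c_1k_0/2\bigr)+Nr^\ell,
\]
which tends to $0$.
\end{proof}

\section{Proof of the smoothing inequality}\label{sec:smooth}

In this section and the next, $V$, $Q$, $d$, $L$, $m_0$ and the carries refer to
the admissible pair $(\lambda,\Delta_3)$. Fix $z\in S$ and write
\[
\omega_n=P_zM_{\lambda^n}\Delta_3,\qquad x_{n,v}=P_z(\lambda^nv).
\]
For a nonzero $f\ge0$ in $L^q(\R)$ put
\[
\kappa_n(f)=\|f\|_q^{-q}\sum_{v\in V}
\|f^{q/2}-\tau_{x_{n,v}}f^{q/2}\|_2^2 .
\]

\begin{lem}\label{lem:gain}
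$\kappa_n(f)+\kappa_n(f*\omega_n)\lesssim\log\|f\|_q-\log\|f*\omega_n\|_q$.
\end{lem}

\begin{proof}
Let $p_a$ be the mass of the atom $a$ of $\Delta_3$, and let $p_*=\min_ap_a$.
For numbers $u_a\ge0$,
\begin{equation}\label{eq:convex}
\sum_ap_au_a^q-\Bigl(\sum_ap_au_a\Bigr)^q
\gtrsim\max_{a,a'}\bigl(u_a^{q/2}-u_{a'}^{q/2}\bigr)^2 .
\end{equation}
To see this, normalize so that the largest $u_a$ is $1$, and let $u$ be the
smallest. Move mass $p_*$ from each of $1$ and $u$ to their midpoint, and apply
Jensen's inequality. The left side is then seen to be at least
\[
2p_*\Bigl(\frac{1+u^q}2-\Bigl(\frac{1+u}2\Bigr)^q\Bigr)
\gtrsim(1-u)^2\gtrsim(1-u^{q/2})^2 .
\]

Assume $\|f\|_q=1$, take $u_a=f(x-P_z(\lambda^na))$, and integrate
(\ref{eq:convex}). This gives
\[
\kappa_n(f)\lesssim1-\|f*\omega_n\|_q^q\le-q\log\|f*\omega_n\|_q .
\]
The value of $f*\omega_n$ at $x$ lies between the smallest and the largest
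$u_a$. So $(f*\omega_n)^{q/2}$ is within $\kappa_n(f)^{1/2}$, in $L^2$, of a
translate of $f^{q/2}$. Since $\|f*\omega_n\|_q\ge p_*$, the triangle
inequality gives $\kappa_n(f*\omega_n)\lesssim\kappa_n(f)$.
\end{proof}

The following proposition bounds the cost of deleting every frequency that has
a carry in a given set of positions.

\begin{prop}\label{prop:LS}
For every finite $W\subset\Z_{\ge0}$ there is a probability measure $\pi_W$ on
$\R$ with the following properties.
\begin{enumerate}
\item $\widehat{\pi_W}(t)=0$ if
$\sum_{h=0}^dQ_h\lfloor tx_{j-h,v}\rceil\ne0$ for some $v\in V$ and some $j$
with $[j-d,j]\subset W$.
\item For every nonzero $f\ge0$ in $L^q(\R)$,
\[
\log\|f\|_q\le\log\|f*\pi_W\|_q+C\sum_{n\in W}\kappa_n(f),
\]
where $C$ does not depend on $W$, $z$ or $f$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $J=\{j:[j-d,j]\subset W\}$. Let $u_{j,v}$, for $(j,v)\in J\times V$, be
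independent and uniform on $[0,1]$. For $(n,v)\in W\times V$ put
\[
s_{n,v}=\sum_{j\in J\cap[n,n+d]}Q_{j-n}u_{j,v}.
\]
By Poisson summation, for $s,x\in\R$ and $\varepsilon=x-\lfloor x\rceil$,
\begin{equation}\label{eq:poisson}
\sum_{y\in\Z}\zeta(y-s)e(xy)=\widehat\zeta(\varepsilon)e(\varepsilon s).
\end{equation}
In particular, $y\mapsto\zeta(y-s)$ is a probability vector on $\Z$. Given the
$u_{j,v}$, let $y_{n,v}$ be independent random integers with laws
$\zeta(\cdot-s_{n,v})$. Let $\pi_W$ be the law of
\[
X=\sum_{(n,v)\in W\times V}y_{n,v}x_{n,v}.
\]

Put $\varepsilon_{n,v}=tx_{n,v}-\lfloor tx_{n,v}\rceil$. By (\ref{eq:poisson}),
\[
\widehat{\pi_W}(t)=\prod_{(n,v)\in W\times V}\widehat\zeta(\varepsilon_{n,v})
\prod_{(j,v)\in J\times V}\int_0^1
e\Bigl(u\sum_{h=0}^dQ_h\varepsilon_{j-h,v}\Bigr)du .
\]
Since $\sum_hQ_hx_{j-h,v}=P_z(\lambda^jvQ(\theta))=0$, the inner sum is the
integer $-\sum_hQ_h\lfloor tx_{j-h,v}\rceil$. This proves (1).

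For (2) assume $\|f\|_q=1$. Let $U$ be independent of everything above, with
density $g=f^q$. Then $Z=U+X$ has density $G=g*\pi_W$, and the mutual
information of $X$ and $Z$ is $I(X;Z)=\E\log(g(U)/G(Z))$. By the inequalities of
H\"older and Jensen,
\[
\|f*\pi_W\|_q\ge\int(f*\pi_W)\,G^{1-1/q}
=\E\Bigl(\frac{G(Z)}{g(U)}\Bigr)^{1-1/q}\ge e^{-(1-1/q)I(X;Z)}.
\]
It remains to show that $I(X;Z)\lesssim\sum_{n\in W}\kappa_n(f)$.

Realize each $y_{n,v}$ as a function of $s_{n,v}$ and of an auxiliary uniform
variable of its own. Let $\Xi=(\Xi_1,\dots,\Xi_M)$ list the $u_{j,v}$ and the
auxiliary variables. These are independent, and $X$ is a function of them. By
the chain rule and independence,
\[
I(X;Z)\le\sum_iI(\Xi_i;Z\mid\Xi_{<i})\le\sum_iI(\Xi_i;Z\mid\Xi_{\ne i}).
\]
The variable $\Xi_i$ affects $y_{n,v}$ only for $(n,v)$ in a set $R_i$ of at
most $d+1$ elements, and each $(n,v)$ lies in at most $d+2$ of these sets. Let
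$y^i=(y_{n,v})_{(n,v)\in R_i}$, $x^i=(x_{n,v})_{(n,v)\in R_i}$ and
$Z_i=U+y^i\cdot x^i$. Since $Z-Z_i$ is a function of $\Xi_{\ne i}$,
\[
I(\Xi_i;Z\mid\Xi_{\ne i})=I(\Xi_i;Z_i\mid\Xi_{\ne i})
\le I(\Xi;Z_i)=I(y^i;Z_i).
\]
It therefore suffices to prove that
\begin{equation}\label{eq:local}
I(y^i;Z_i)\lesssim\delta_i,\quad\text{where }
\delta_i=\sum_{(n,v)\in R_i}\|\sqrt g-\tau_{x_{n,v}}\sqrt g\|_2^2 .
\end{equation}

Let $P$ be the law of $y^i$, and put $g_y=\tau_{y\cdot x^i}g$ and
$\bar g=\sum_yP(y)g_y$. We use the elementary inequality
\[
w\log w-w+1\lesssim(1+\log^+w)(\sqrt w-1)^2\qquad(w\ge0)
\]
with $w=g_y/\bar g\le1/P(y)$. It gives
\[
I(y^i;Z_i)=\sum_yP(y)\int g_y\log\frac{g_y}{\bar g}
\lesssim\sum_yP(y)\Bigl(1+\log\frac1{P(y)}\Bigr)
\|\sqrt{g_y}-\sqrt{\bar g}\|_2^2 .
\]
By the convexity of $b\mapsto(\sqrt a-\sqrt b)^2$, followed by the triangle and
Cauchy--Schwarz inequalities,
\[
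\|\sqrt{g_y}-\sqrt{\bar g}\|_2^2
\le\sum_{y'}P(y')\|\sqrt{g_y}-\sqrt{g_{y'}}\|_2^2
\le\delta_i\sum_{y'}P(y')|y-y'|^2 .
\]
Since $|s_{n,v}|\le|Q|$ and $|R_i|\le d+1$, the function $P(y)$ decays faster
than any power of $|y|$, uniformly in $i$ and $W$. This proves
(\ref{eq:local}).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{prop}\label{prop:polylog}
In the admissible case there is $C$ such that $Y_{\mu_3}(N)\le(\log N)^C$ for
all large $N$.
\end{prop}

\begin{proof}
It suffices to show that
$Y_{\mu_3}(N)\lesssim Y_{\mu_3}(\lfloor2\sqrt N\rfloor)$ for large $N$, since
$O(\log\log N)$ iterations of this lead to a bounded scale.

Fix $z$, take $B_2$ from Proposition \ref{prop:few}, and put
$\varrho=(\log N)^{-1/2}$. As $|B_2|\le N^{o(1)}$, there is an integer
$N_0\in[\sqrt N,2\sqrt N]$ such that $(N_0,N_0+N^{1/3}]$ does not meet $B_2$.
Let $B=B_2\cap(N_0,N]$. For $T\subset(N_0,N]$ let $\sigma_T$ be the convolution
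of $P_z\mu_2$ with all the $\omega_n$ for which $n\in[0,N_0]\cup T$. Put
\[
F(T)=\log[\sigma_T]_N-\log[\sigma_\emptyset]_{N_0},\qquad
\mathcal K(T)=\sum_{N_0<n\le N}\kappa_n(\sigma_T*\chi_N).
\]
We claim that there is a constant $C_2$ such that
\begin{equation}\label{eq:claim}
F(T)\le C_2+C_2\varrho\,\mathcal K(T)\quad\text{for all }T\subset(N_0,N].
\end{equation}

If $B$ is empty this follows from (\ref{eq:growth}) and (N1), so assume that it
is not. Fix $T$, write $\mathcal K=\mathcal K(T)$, and for $I\subset(N_0,N]$ let
$\kappa(I)=\sum_{n\in I}\kappa_n(\sigma_T*\chi_N)$. Let $m_j=m_0L^j$, and let $J$
be maximal with $m_J\le N^{1/3}$. For $b\in B$ and $0\le j\le J$ we have
$(b-m_j,b]\subset(N_0,N]$, and the numbers
\[
t_j=\kappa((b-m_j,b])+\mathcal K/|B|
\]
lie between $\mathcal K/|B|$ and $2\mathcal K$. Since $J\gtrsim\log N$ and
$\log|B|\le(\log N)^{1/3}$, we have $(1+\varrho)^J\ge2|B|$. Hence
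$t_{j+1}\le(1+\varrho)t_j$ for some $j<J$. With $m(b)=m_j$, the intervals
\[
I_b=(b-m(b),b],\qquad W_b=(b-Lm(b),b-m(b)]
\]
therefore satisfy $\kappa(W_b)\le\varrho(\kappa(I_b)+\mathcal K/|B|)$.

Select the largest $b\in B$, then the largest element of $B$ that is not in
$I_b$, and so on. The selected intervals $I_b$ are disjoint and cover $B$. If
$W$ is the union of the corresponding $W_b$, then
\begin{equation}\label{eq:cheap}
\kappa(W)\le2\varrho\,\mathcal K .
\end{equation}

Let $b$ be selected, $n\in I_b$ and $t\in\operatorname{supp}\widehat{\psi_n}$.
Then $\xi=t\bar z\lambda^b$ satisfies $r^{m(b)}\le|\xi|\le1/r$. By
(\ref{eq:block}) we have $c_{i,v}(\xi)\ne0$ for some $v\in V$ and
$m(b)\le i<Lm(b)-d$. With $j=b-i$ we have $[j-d,j]\subset W_b$ and
$c_{i,v}(\xi)=\sum_hQ_h\lfloor tx_{j-h,v}\rceil$. So $\widehat{\pi_W}(t)=0$ by
Proposition \ref{prop:LS}(1).

It follows that $d_n(\sigma_T*\pi_W)=0$ for all $n\in B$. The other
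$n\in(N_0,N]$ are controlled by Proposition \ref{prop:few}. Thus, by
(\ref{eq:growth}) and (N1),
\[
[\sigma_T*\pi_W]_N\lesssim[\sigma_T*\pi_W]_{N_0}\le[\sigma_\emptyset]_{N_0}.
\]
Now (\ref{eq:claim}) follows from (\ref{eq:cheap}) and Proposition
\ref{prop:LS}(2), applied to $f=\sigma_T*\chi_N$.

Next we add the missing digits at random. For $0\le s\le1$ let $T_s$ contain
each $n\in(N_0,N]$ independently with probability $s$, and put
$\Phi(s)=\E F(T_s)-C_2$. This is a polynomial in $s$. Differentiating it (the
Margulis--Russo formula) gives
\[
-\Phi'(s)=\sum_{N_0<n\le N}
\E\bigl(F(T_s\setminus\{n\})-F(T_s\cup\{n\})\bigr).
\]
Apply Lemma \ref{lem:gain} to $f=\sigma_{T_s\setminus\{n\}}*\chi_N$. Whether or
not $n\in T_s$, the $n$th difference is $\gtrsim\kappa_n(\sigma_{T_s}*\chi_N)$.
Together with (\ref{eq:claim}) this gives $-\Phi'\ge(c/\varrho)\Phi$ for a
constant $c>0$. By (\ref{eq:growth}) and Proposition \ref{prop:few} we have
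$\Phi(0)\le C(1+|B|)$. Hence, for large $N$,
\[
\Phi(1)\le e^{-c/\varrho}\Phi(0)
\le2C\exp\bigl((\log N)^{1/3}-c(\log N)^{1/2}\bigr)\le1 .
\]
By (N1) and (N2) we conclude that
\[
[P_z\mu_3]_N\le[\sigma_{(N_0,N]}]_N\lesssim[\sigma_\emptyset]_{N_0}
\lesssim[P_z\mu_3]_{N_0}\lesssim Y_{\mu_3}(\lfloor2\sqrt N\rfloor).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that there is $\gamma>0$ such that, uniformly in $z$,
\begin{equation}\label{eq:tail}
\sum_{n>N}\|P_z\nu*\psi_n\|_q\lesssim N^{-\gamma}.
\end{equation}

Consider the admissible case. By (\ref{eq:absolute}) with $j=4$, by
(\ref{eq:log}), and by Proposition \ref{prop:polylog}, there is $0<\gamma<1$
with $\|P_z\nu*\psi_n\|_q\lesssim n^{-2\gamma}$. Take $B_1$ from Proposition
\ref{prop:few} with $\epsilon=\gamma$. Use the last bound for $n\in B_1$. For
the other $n$ use the first estimate of that proposition, together with
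$[P_z\nu]_{n-1}\le Y_{\mu_3}(n-1)$. We get
\[
\sum_{N/2<n\le N}\|P_z\nu*\psi_n\|_q
\lesssim N^\gamma N^{-2\gamma}+N^{-1}(\log N)^C\lesssim N^{-\gamma}.
\]
Summing over dyadic ranges gives (\ref{eq:tail}).

If instead the original parameter lies outside $\mathcal E$, then
$\widehat{\eta_1}$ has power decay, and we argue as in \cite{Sh1,SS1}. The
interpolation in the proof of Lemma \ref{lem:onescale} gives
$\|P_z\nu*\psi_n\|_q\lesssim e^{-cn}Y_{\mu_0}(n)$ for some $c>0$. So
(\ref{eq:tail}) follows from Lemma \ref{lem:subexp}.

By (\ref{eq:tail}) the functions $P_z\nu*\phi_N$ converge in $L^q(\R)$. They
converge to $P_z\nu$ as distributions, which proves (1). Moreover,
\[
\|(P_z\nu-P_{z'}\nu)*\phi_N\|_q
\le\|(\phi_N)'\|_q\int|P_zw-P_{z'}w|\,d\nu(w)\lesssim r^{-2N}|z-z'| .
\]
Hence $\|P_z\nu-P_{z'}\nu\|_q\lesssim N^{-\gamma}+r^{-2N}|z-z'|$. Choosing $N$
with $r^{4N}$ comparable to $|z-z'|$ proves (2).

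Assume the SSC. By \cite[Proposition 5.2]{Rap2}, statement (3) holds for every
homogeneous self-similar measure with the SSC and an irrational rotation whose
projections all lie in $L^q(\R)$. Statement (4) is derived in
\cite[Section 7]{Rap2} from self-similarity and the two bounds
\[
\sup_z\|P_z\nu\|_q<\infty,\qquad
\inf_z\mathcal L(P_z(\operatorname{supp}\nu))>0,
\]
with no further use of the parameter. The first bound follows from (2), and the
second follows from the first by H\"older's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:pisot} and of the corollaries}
\label{sec:rest}

\begin{proof}[Proof of Theorem \ref{thm:pisot}]
Write $\nu=\nu_{\lambda,\Delta}$ and $A=\operatorname{supp}\Delta$. After
applying a similarity we may assume that $A\subset\Z[\theta]$. Let
$R=\Z[\theta,\theta^{-1}]$, regarded as a discrete group. For $\beta\in R$ the
numbers $\|2\re(\beta\theta^n)\|_\T$ decay exponentially as $|n|\to\infty$. For
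$n\to+\infty$ this is because the trace of $\beta\theta^n$ is eventually an
integer. Hence each $(a_n)\in A^\Z$ defines a character
\[
\beta\mapsto\prod_{n\in\Z}e\bigl(2\re(\beta a_n\theta^n)\bigr)
\]
of $R$. The resulting map $A^\Z\to\widehat R$ intertwines the shift with the
automorphism dual to multiplication by $\theta$.

The Haar measure of $\widehat R$ has entropy equal to the logarithmic Mahler
measure of $\theta$ \cite{LSW}, which is $2\log|\theta|$. The SSC gives
$|A|<|\theta|^2$, so the image of $\Delta^\Z$ has smaller entropy and is not the
Haar measure. Thus its Fourier coefficient at some $\beta\ne0$ is nonzero. This
coefficient equals $\lim_N\widehat\nu(\xi_N)$, where
$\xi_N=2\overline{\beta\theta^N}$. So there is $c>0$ with
$|\widehat\nu(\xi_N)|>c$ for all large $N$.

For each $k\ge1$ the set of $z\in S$ such that $|\widehat\nu(tz)|>c$ for some
$t>k$ is open. It contains $\xi_N/|\xi_N|$ for all large $N$, so it is dense. If
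$z$ lies in all of these sets, then $P_z\nu$ is not absolutely continuous, by
the Riemann--Lebesgue lemma. Being an infinite convolution of discrete
measures, it is then singular by the Jessen--Wintner law of pure types.
\end{proof}

The corollary in the introduction follows at once. Under its hypotheses, either
$(\lambda,\Delta)$ is admissible and Theorem \ref{thm:main} applies, or else
Theorem \ref{thm:pisot} applies.

\begin{proof}[Proof of Corollary \ref{cor:sets}]
Admissibility does not depend on the weights, so in (1) we may take them equal.
Then $D_2(\nu)=\dim_H\nu=s$. By Theorem \ref{thm:main}(3), the set
$K\cap P_z^{-1}\{x\}$ has dimension at least $s-1$ for $P_z\nu$-a.e.\ $x$. By
Marstrand's slicing inequality it has dimension at most $s-1$ for
$\mathcal L$-a.e.\ $x$. So the set in (1) has full $P_z\nu$-measure. As in
\cite[Section 6]{Rap2}, the Cauchy--Schwarz inequality shows that its length is
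at least $\|P_z\nu\|_2^{-2}$, which is bounded below.

For (2) we pass to a homogeneous subsystem, as in \cite{PS}. Fix $1<s'<s$. For
small $\delta$ there are at least $\delta^{-s'}$ compositions $f_u$ of the maps
$f_i$, with contraction ratios comparable to $\delta$, such that the sets
$f_u(K)$ are pairwise disjoint. Their linear parts take
$O((\log\frac1\delta)^{|\Lambda|})$ values. Keep the $f_u$ that have the most
frequent one.

Choose $i,j$ with $|\lambda_i|_*<1$ and $\arg\lambda_j\notin\pi\Q$. One of the
two systems $\{f_if_u\}_u$ and $\{f_if_jf_u\}_u$ has an irrational rotation. It
is homogeneous, satisfies the SSC, and for small $\delta$ its attractor is a
subset of $K$ of dimension greater than $1$. Its contraction $\lambda$ satisfies
$|\lambda|_*<1$, so $1/\lambda$ is not an algebraic integer. Thus (A) holds, and
(2) follows from (1).
\end{proof}

\begin{thebibliography}{Rap2}

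\bibitem[ARW]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Smooth
projections of self-similar measures}, arXiv:2607.15635.

\bibitem[Ba]{Ba} A. Baker, \emph{Transcendental number theory}, Cambridge
University Press, 1975.

\bibitem[BG]{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine
geometry}, Cambridge University Press, 2006.

\bibitem[Br]{Br} J. Br\'emont, \emph{Self-similar measures and the Rajchman
property}, arXiv:1910.03463.

\bibitem[BS]{BS} A. Bufetov and B. Solomyak, \emph{On the modulus of continuity
for spectral measures in substitution dynamics}, Adv. Math. 260 (2014).

\bibitem[HS]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and
projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem[HK]{HK} B. Hunt and V. Kaloshin, \emph{How projections affect the
dimension spectrum of fractal measures}, Nonlinearity 10 (1997).

\bibitem[JS1]{JS1} X. Jin and T. Sahlsten, \emph{Absolute continuity of
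projections and dimension conservation for self-similar sets and measures},
arXiv:2609.29301.

\bibitem[JS2]{JS2} X. Jin and T. Sahlsten, \emph{Diophantine conditions for
absolute continuity of projections for self-similar measures},
arXiv:2611.12607.

\bibitem[Ki]{Ki} S. Kittle, \emph{Absolute continuity of self similar
measures}, arXiv:2103.12684.

\bibitem[LSW]{LSW} D. Lind, K. Schmidt and T. Ward, \emph{Mahler measure and
entropy for commuting automorphisms of compact groups}, Invent. Math. 101
(1990).

\bibitem[NPS]{NPS} F. Nazarov, Y. Peres and P. Shmerkin, \emph{Convolutions of
Cantor measures without resonance}, Israel J. Math. 187 (2012).

\bibitem[PSS]{PSS} Y. Peres, W. Schlag and B. Solomyak, \emph{Sixty years of
Bernoulli convolutions}, in Fractal geometry and stochastics II, Birkh\"auser,
2000.

\bibitem[PS]{PS} Y. Peres and P. Shmerkin, \emph{Resonance between Cantor
sets}, Ergodic Theory Dynam. Systems 29 (2009).

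\bibitem[Rap1]{Rap1} A. Rapaport, \emph{A self-similar measure with dense
rotations, singular projections and discrete slices}, arXiv:1703.09977.

\bibitem[Rap2]{Rap2} A. Rapaport, \emph{On self-similar measures with
absolutely continuous projections and dimension conservation in each
direction}, arXiv:1809.09923.

\bibitem[Sh1]{Sh1} P. Shmerkin, \emph{On the exceptional set for absolute
continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).

\bibitem[Sh2]{Sh2} P. Shmerkin, \emph{On Furstenberg's intersection conjecture,
self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189
(2019).

\bibitem[SS1]{SS1} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of
self-similar measures, their projections and convolutions}, Trans. Amer. Math.
Soc. 368 (2016).

\bibitem[SS2]{SS2} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of
complex Bernoulli convolutions}, Math. Proc. Cambridge Philos. Soc. 161 (2016).

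\bibitem[Va]{Va} P. Varj\'u, \emph{Absolute continuity of Bernoulli
convolutions for algebraic parameters}, J. Amer. Math. Soc. 32 (2019).

\bibitem[VY]{VY} P. Varj\'u and H. Yu, \emph{Fourier decay of self-similar
measures and self-similar sets of uniqueness}, Anal. PDE 15 (2022).

\end{thebibliography}

\end{document}
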